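\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
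\newcommand{\di}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sing}{\mathrm{sing}}

\title{On the argument shift method and the Bethe ansatz\\ for Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bethe ansatz for the quantum argument shift and Gaudin Hamiltonians is
complete for every symmetrizable Kac--Moody algebra. The Bethe equations, suitably extended
to colliding roots, define a finite scheme. We show that a weight space in a tensor product
of integrable highest weight modules is the regular representation of the algebra of
functions on this scheme. For real parameters the spectrum is simple and all solutions are
real. For the zero shift the same holds on spaces of singular vectors of dominant weight.
The proofs do not use the Feigin--Frenkel center.
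\end{abstract}

\section{Introduction}

Let $\g$ be a simple Lie algebra over $\CC$. The derivatives of the invariants in
${\rm S}(\g)$ along a fixed element $\mu$ generate the Poisson commutative
{\em Mishchenko--Fomenko subalgebra} \cite{mf}. Vinberg's problem of lifting it to
${\rm U}(\g)$ was solved for regular $\mu$ in \cite{r1} and \cite{fft}, where the lift
$\Ac_\mu$ is an image of the Feigin--Frenkel center. For classical $\g$, Ikeda, Molev and
Sharygin \cite{ims} obtained generators of $\Ac_\mu$ from Casimir elements by means of
quasi-derivations. Their proofs exploit the fact that, for generic $\mu$, this algebra is
determined by the Cartan subalgebra $\h$ and the quadratic elements
\begin{equation}\label{quad}
\sum_{\al>0}\frac{(\al,h)}{(\al,\mu)}\,f_\al e_\al,\qquad h\in\h.
\end{equation}

Once the commuting operators are constructed, the main problem is to diagonalize them.
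Feigin, Frenkel and Rybnikov \cite{ffr} proved that for regular $\mu$ the algebra $\Ac_\mu$
has a cyclic vector in each irreducible finite-dimensional module, and described its
spectrum by opers. The corresponding theorem for the Gaudin model with zero shift is due to
Mukhin, Tarasov and Varchenko \cite{mtv} for $\mathfrak{gl}_N$, and to Rybnikov \cite{r2}
for all simple $\g$.

The operators \eqref{quad}, the Gaudin Hamiltonians and the Bethe equations make sense for
all symmetrizable Kac--Moody algebras \cite{sv}, \cite{fmtv}. In this generality Mukhin and
Varchenko conjectured that solutions of the Bethe equations, grouped into populations, count
tensor product multiplicities \cite{mv1} and correspond to characters of a Bethe algebra
\cite{mv3}. They settled the case of one tensor factor and zero shift in \cite{mv3}.
In affine types the spectral problem is the subject of conjectures of Feigin and Frenkel
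\cite{ff}; see also \cite{lvy}. The proofs in \cite{ffr} and \cite{r2} rest on the
representation theory of the loop algebra of $\g$ at the critical level, which is not
available when $\g$ itself is infinite-dimensional. To our knowledge, completeness of the
Bethe ansatz has not been established for any such $\g$. Our goal is to prove it for all of
them.

From now on $\g$ is a symmetrizable Kac--Moody algebra \cite{k} with simple roots
$\al_1,\dots,\al_r$, positive root cone $Q_+$ and Weyl group $W$. Identify $\h$ with $\h^*$
by the invariant form, and put $d_i=(\al_i,\al_i)/2$ and $a_{ij}=(\al_i,\al_j)/d_i$. Choose
$\rho$ with $(\rho,\al_i)=d_i$, and normalize the generators by $[e_i,f_i]=\al_i$. The symbol
$f_\ga e_\ga$ stands for the sum over dual bases of $\g_{-\ga}$ and $\g_\ga$.

Fix distinct {\em sites} $z_1,\dots,z_m\in\CC$, dominant integral weights
$\la_1,\dots,\la_m$ with sum $\la$, and $\be=\sum n_i\al_i\in Q_+$. Let $V_\be$ be the
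subspace of weight $\la-\be$ in $V=L(\la_1)\otimes\dots\otimes L(\la_m)$, equipped with the
tensor product of the Shapovalov forms. We call $\mu\in\h$ {\em admissible} if
$(\mu,\ga)\ne0$ for all $\ga\in Q_+$ with $0<\ga\leqslant\be$. All strictly dominant $\mu$
are admissible, and in finite type every regular $\mu\in\h$ is $W$-conjugate to an admissible
one. The {\em argument shift} and {\em Gaudin Hamiltonians} on $V_\be$ are
\[
T_h=\sum_s z_sh^{(s)}+\sum_{\al>0}\frac{(\al,h)}{(\al,\mu)}\,f_\al e_\al,\qquad
H_s=\mu^{(s)}+\sum_{s'\ne s}\frac{\Omega_{ss'}}{z_s-z_{s'}},
\]
where $\Omega$ is the Casimir tensor and a superscript indicates the tensor factor.

Put $n=\sum n_i$. Assign a color $i(a)$ to each label $a\in[n]=\{1,\dots,n\}$, using the
color $i$ exactly $n_i$ times. Write $\be_a=\al_{i(a)}$ and $\be_C=\sum_{a\in C}\be_a$. The
{\em Bethe equations} for $t_1,\dots,t_n$ are $\di_a\Phi=(\mu,\be_a)$, where
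$\di_a=\di/\di t_a$ and
\[
\Phi=\sum_{a<b}(\be_a,\be_b)\log(t_a-t_b)-\sum_{a,s}(\be_a,\la_s)\log(t_a-z_s).
\]
Taken literally, these equations may have too few solutions \cite{mv2}, so the roots must be
allowed to collide. Let $\Yc_\be\cong\CC^{2n}$ be the space of collections
$(y_i,p_i)_{i=1}^r$, where $y_i$ is a monic polynomial of degree $n_i$ and
$p_i\in\CC[x]/(y_i)$. Write $y_i=\prod_{i(a)=i}(x-t_a)$ and $p(t_a)=p_{i(a)}(t_a)$.
Let $\La^\circ_\be$ be the locus where all $t_a$ and $z_s$ are distinct and
$p(t_a)=\di_a\Phi$ for all $a$. Its closure $\La_\be$ is an irreducible variety of dimension
$n$. Define the {\em Bethe scheme} by the $n$ equations
\[
\Xc_\be(\mu)=\{(y,p)\in\La_\be\ \mid\ p_i=(\mu,\al_i)\ \text{ for all }i\}.
\]
Its points in $\La_\be^\circ$ are the usual solutions. Remark~\ref{rem:test} characterizes
all its points by Wronskian equations. The {\em Bethe vector} is a rational function $\om$ on
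$\La_\be$ with values in $V_\be$, recalled in Sec.~\ref{sec:vec}.

\begin{thm}\label{thm:A}
Let $\mu$ be admissible. Then $\Xc_\be(\mu)$ is a finite complete intersection of length
$\dim V_\be$. The algebra $\CC[\Xc_\be(\mu)]$ acts on $V_\be$ by symmetric operators, which
include all $T_h$ and $H_s$, and $V_\be$ is a free module of rank one. The rational map
$[\om]:\La_\be\dashrightarrow\mathbb P(V_\be)$ is regular at the points of $\Xc_\be(\mu)$ and
takes them bijectively to the eigenlines of this algebra.

If all $z_s$ and $(\mu,\al_i)$ are real, then $\Xc_\be(\mu)$ consists of $\dim V_\be$ distinct
real points, and the Bethe lines give an orthogonal decomposition of $V_\be$.
\end{thm}

Here a point is {\em real} if the polynomials $y_i$ have real coefficients. Let
$V^\sing_\be\subset V_\be$ be the space of singular vectors. Its dimension is the
multiplicity of $L(\la-\be)$ in $V$.

\begin{thm}\label{thm:B}
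Let $\mu=0$ and let $\la-\be$ be dominant. Then all assertions of Theorem~\ref{thm:A}, except
the one about $T_h$, hold with $V_\be$ replaced by $V_\be^\sing$. In particular, for real
$z_s$ the multiplicity of $L(\la-\be)$ in $V$ equals the number of points of $\Xc_\be(0)$, and
all these points are real.
\end{thm}

Theorem~\ref{thm:B} gives the correspondence predicted in \cite{mv1} and \cite{mv3}, with
$\Xc_\be(0)$ serving as the set of Bethe data. For finite-dimensional $\g$ and $m=1$, the
algebra in Theorem~\ref{thm:A} is the image of $\Ac_\mu$; see Proposition~\ref{prop:fin}.
In affine types we do not identify its elements with the local integrals of motion
conjectured in \cite{ff} and \cite{lvy}.

The proof has three steps. In Sec.~\ref{sec:var} we show that $\La_\be$ is smooth, by
extending the reproduction procedure of \cite{mv1} to colliding roots. In
Sec.~\ref{sec:count} we count the points of the Bethe scheme by imitating Kac's proof of the
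character formula, with limit cycles in place of Verma modules. In Sec.~\ref{sec:vec} we map
$V_\be^*$ onto the fiber of a rank one sheaf on $\La_\be$. The count then forces this map to
be bijective, and smoothness forces the sheaf to be locally free. The labelled Lie algebra
and the Bethe vector identities used in that step go back to \cite{sv} and \cite{fmtv}, and
the action of functions on a critical set is modelled on \cite{v}. The passage from cyclicity
to reality is the one used in \cite{mtv}.

\section{The Bethe variety}\label{sec:var}

The varieties $\La_\be$ are defined for arbitrary complex weights $\la_s$ and any
$m\geqslant0$. Until Lemma~\ref{lem:bound} inclusive we work in this generality. Set
\[
\ka(\la,\ga)=\tfrac12(\ga,\ga)-(\la+\rho,\ga)=\tfrac12\big(|\la+\rho-\ga|^2-|\la+\rho|^2\big).
\]

We will often use {\em factorization}. Split $\be=\be'+\be''$ and divide the sites into two
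groups. Consider $y'$ and $y''$ of degrees $\be'$ and $\be''$, such that no root of $y'$ is a
root of $y''$ or a site of the second group, and vice versa. Put
\[
\varphi'_i=\sum_j(\al_i,\al_j)\,\di_x\log y'_j-\sum_{s\text{ in the first group}}
\frac{(\al_i,\la_s)}{x-z_s},
\]
and define $\varphi''_i$ likewise. The formulas
\begin{equation}\label{fact}
y_i=y'_iy''_i,\qquad p_i\equiv p'_i+\varphi''_i\bmod y'_i,\qquad
p_i\equiv p''_i+\varphi'_i\bmod y''_i
\end{equation}
define a local biholomorphism $\Yc_{\be'}\times\Yc_{\be''}\to\Yc_\be$, which depends
holomorphically on the weights. It preserves the equations of $\La^\circ$, and so locally
identifies $\La_{\be'}\times\La_{\be''}$ with $\La_\be$.

Next, let $C\subset[n]$. On $\La^\circ_\be$ we have the {\em sum rules}
\begin{equation}\label{sum}
\sum_{a\in C}p(t_a)=\sum_{a\in C}R_a,\qquad
\sum_{a\in C}t_a\,p(t_a)=\sum_{a<b\in C}(\be_a,\be_b)+\sum_{a\in C}t_aR_a,
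\end{equation}
where
$R_a=\sum_{b\notin C}(\be_a,\be_b)/(t_a-t_b)-\sum_s(\be_a,\la_s)/(t_a-z_s)$.
They persist at limit points, also if the weights vary, provided that the roots labelled by
$C$ differ from the other roots and from the sites. If the only site is $0$, then
\begin{equation}\label{euler}
\sum_{a\in[n]}t_a\,p(t_a)=\ka(\la,\be)\qquad\text{on all of }\La_\be .
\end{equation}

\begin{lem}\label{lem:bound}
Let $(\la_1,\dots,\la_m,\mu)$ range over a compact set on which $\mu$ is admissible. Then the
points with $p_i=(\mu,\al_i)$ in the closure of the family $\La_\be^\circ$ form a bounded
set. In particular, $\Xc_\be(\mu)$ is finite. If $m=0$ and $\be\ne0$, it is empty.
\end{lem}

\begin{proof}
Take a sequence of such points with $t_a\to\infty$ for some $a$. After passing to a
subsequence, each difference $t_b-t_a$ is bounded or tends to infinity. Let $C$ consist of
the labels $b$ of the first kind. The first sum rule gives $(\mu,\be_C)\to0$, contrary to
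admissibility. For the last claim take $C=[n]$.
\end{proof}

In the rest of this section the weights are dominant integral. Put
$\Pi_i=\prod_s(x-z_s)^{\langle\la_s,\al_i^\vee\rangle}$. Let $\Delta$ be a closed disc
containing the sites in its interior, and let $R$ be a local Artin $\CC$-algebra. A
{\em datum} over $R$ is a collection $Y_i,U_i\in R\otimes\Oc(\Delta)$, $1\leqslant i\leqslant r$,
where $U_i$ is invertible and $Y_i$ is invertible near $\di\Delta$. The Weierstrass
factorization $Y_i=y_iu_i$, with $y_i$ monic and $u_i$ invertible on $\Delta$, attaches to the
datum an $R$-point $(y,p)$ of some $\Yc_\be$:
\begin{equation}\label{point}
d_i\,\di_x\log\Big(U_i\prod_ju_j^{-a_{ij}}\Big)=p_i+y_ig_i,\qquad\deg p_i<\deg y_i.
\end{equation}
We call it a {\em Bethe datum} if this point lies in $\La_\be(R)$. The point, the units
$u_i$, the functions $g_i$ and the values of the $U_i$ at the center of $\Delta$ determine
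the datum, and they can be prescribed independently. Hence
\begin{equation}\label{lift}
\text{along a surjection $R'\to R$, a lift of the point extends to a lift of the datum.}
\end{equation}
The same is true if $R'$ is the local ring of an analytic germ. Set
\[
W_i=U_i\,\Pi_i\prod_{j\ne i}Y_j^{-a_{ij}},\qquad \tau_i=W_i/Y_i^2 .
\]
A datum over $\CC$ is {\em generic} if the zeros of $Y_1\cdots Y_r$ are simple and differ
from the sites. By \eqref{point}, a generic datum is a Bethe datum if and only if all residues
of all $\tau_i$ vanish.

\begin{lem}\label{lem:rep}
For a Bethe datum over $R$ and any $i$, the equation
\begin{equation}\label{wr}
Y_i\,\di_x\wt Y-\wt Y\,\di_xY_i=W_i
\end{equation}
has a solution $\wt Y\in R\otimes\Oc(\Delta)$, unique up to adding an element of $RY_i$.
Replacing $Y_i$ by any solution invertible near $\di\Delta$ gives a Bethe datum.
\end{lem}

\begin{proof}
Uniqueness follows by dividing by $Y_i^2$ near $\di\Delta$. The point of the datum is a
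homomorphism $\Oc_{\La_\be,\xi}\to R$ for some $\xi$. Extend it to a surjection
$\Oc_\Sigma\to R$, where $\Sigma$ is the germ $(\La_\be,\xi)\times(\CC^k,0)$. By \eqref{lift},
our datum is a specialization of a holomorphic family of Bethe data over $\Sigma$. The germ
$\Sigma$ is reduced, and generic members of the family are dense.

For generic members $\tau_i$ has no residues. Hence $\oint_{\di\Delta}\tau_i\,dx=0$ on
$\Sigma$, and $\wt Y=Y_i\int_{x_0}^x\tau_i\,dx$, with $x_0\in\di\Delta$, is holomorphic near
$\Sigma\times\di\Delta$. For generic members it extends holomorphically to $\Delta$.
Therefore its negative Laurent coefficients vanish on $\Sigma$. This proves existence.

Any given solution over $R$ is the specialization of $\wt Y+c_0Y_i$ for some
$c_0\in\Oc_\Sigma$. Add a coordinate $c$ to $\Sigma$, specializing to $0$, and consider the
family $\widehat Y=\wt Y+(c_0+c)Y_i$. Take a generic member of the old family. By \eqref{wr},
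$\widehat Y$ does not vanish at the zeros of $Y_i$. For all but finitely many $c$ it does not
vanish at the zeros of the other $Y_j$ or at the sites. Its zeros are then simple by
\eqref{wr}, so the new datum is generic.

The new function $\tau_i$ is $-\di_x(Y_i/\widehat Y)$, which has no residues. If $j\ne i$ and
$a_{ij}\ne0$, then $\tau_j$ is multiplied by a power of $\widehat Y/Y_i$. The derivative of
this ratio is the old $\tau_i$, which vanishes at the zeros of $Y_j$. So the residues at these
double poles remain zero. If $a_{ij}=0$, then $\tau_j$ does not change. Thus the new family
consists of Bethe data on a dense subset. Its base is reduced, so its map to the relevant
space $\Yc_{\be'}$ factors through $\La_{\be'}$. Now specialize to $R$.
\end{proof}

Following \cite{mv1}, we call this replacement a {\em reproduction}.

\begin{prop}\label{prop:smooth}
The variety $\La_\be$ is smooth.
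\end{prop}

\begin{proof}
Use induction on $n$, the case $n=0$ being trivial. By factorization and translation, it
suffices to consider a point $\xi$ with all $t_a=0$, in the presence of the single site $0$ of
a weight $\la$, possibly zero. By \eqref{euler} we have $\ka(\la,\be)=0$, that is,
\[
(\be,\la+\rho-\be)=-(\be,\la+\rho)<0.
\]
So $k=\langle\la+\rho-\be,\al_i^\vee\rangle<0$ for some $i$. For any datum over $\CC$ with
point $\xi$, the function $\tau_i$ has order $k-1\leqslant-2$ at $0$. Hence every solution of
\eqref{wr} has order $n_i+k<n_i$ at $0$.

We check the infinitesimal lifting criterion. Let $R'\to R$ be a surjection of local Artin
algebras, and represent an $R$-point of $\La_\be$ at $\xi$ by a Bethe datum. Choose a solution
$\wt Y$ of \eqref{wr}, and shrink $\Delta$ so that its reduction vanishes only at $0$. The
reproduced datum has smaller $n$. By induction and \eqref{lift}, it lifts to a Bethe datum
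over $R'$. Apply Lemma~\ref{lem:rep} to this lift in the same direction $i$. The solutions of
the reverse equation over $R$ are $-Y_i+R\wt Y$, so we can choose a solution over $R'$ which
lifts $-Y_i$. After changing its sign we obtain a Bethe datum over $R'$ lifting the original
one.
\end{proof}

\begin{remark}\label{rem:test}
By factorization, being a Bethe datum over $\CC$ is a local condition in $x$. The proof shows
that it holds if and only if, on a small disc around each point, finitely many reproductions
remove all zeros of the $Y_i$. Applied to $Y_i=y_i$ and
$U_i=e^{\langle\mu,\al_i^\vee\rangle x}$, this is a test for the points of $\Xc_\be(\mu)$.

For example, take two adjoint representations of $\mathfrak{sl}_3$ at the sites $\pm1$, with
$\mu=0$. The invariant vector corresponds to $(y_1,y_2)=(x^2,x^2)$, which is not a solution
in the usual sense. Two reproductions take it, up to scalars, to the usual solution
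$(x^3+x,\,x^4+1)$.\qed
\end{remark}

\begin{prop}\label{prop:refl}
Suppose that the numbers $(\mu,\al_j)$ are linearly independent over $\mathbb Q$, and define
$\be'$ by $\la-\be'=s_i(\la-\be)$. Then $\Xc_\be(\mu)\cong\Xc_{\be'}(s_i\mu)$, where the
latter scheme is understood to be empty if $\be'\notin Q_+$.
\end{prop}

\begin{proof}
Both schemes are finite, so it is enough to compare their points over local Artin algebras
$R$. Put $\mu_j=\langle\mu,\al_j^\vee\rangle$. An $R$-point of $\Xc_\be(\mu)$ gives a Bethe
datum $Y_j=y_j$, $U_j=e^{\mu_jx}$ on any large disc. By Lemma~\ref{lem:rep}, $\tau_i$ has no
residues. As it is $e^{\mu_ix}$ times a rational function, integration by parts gives a
primitive of the same form. Therefore \eqref{wr} has a unique solution
$\wt Y=\mu_i^{-1}e^{\mu_ix}\,\wt y$ with $\wt y\in R[x]$. Comparing leading terms shows that
$\wt y$ is monic of degree $n_i+\langle\la-\be,\al_i^\vee\rangle$. By \eqref{point}, the
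reproduced datum has $p_j=d_j(\mu_j-a_{ji}\mu_i)=(s_i\mu,\al_j)$. This construction is
functorial in $R$, and applying it twice returns $y_i$.
\end{proof}

\section{The number of solutions}\label{sec:count}

For arbitrary complex weights and admissible $\mu$, let $N(\la_1,\dots,\la_m;\be)$ be the
intersection number of $\La_\be$ with the affine subspace $\{p_i=(\mu,\al_i)\}$ of $\Yc_\be$.
We use conservation of number \cite[Ch.~10]{fu}: in a flat family of cycles over a connected
curve, this number is constant as long as the intersection is finite over the curve.
Together with Lemma~\ref{lem:bound}, it shows that $N$ does not depend on $\mu$. For dominant
integral weights, $N$ is the length of $\Xc_\be(\mu)$ by Proposition~\ref{prop:smooth}. Form
the series
\[
\chi(\la_1,\dots,\la_m)=\sum_{\be\in Q_+}N(\la_1,\dots,\la_m;\be)\,e^{\la-\be}.
\]
Call a weight $\eta$ {\em nonresonant} if $\ka(\eta,\ga)\ne0$ for all nonzero $\ga\in Q_+$,
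and fix one such weight $\eta_0$.

\begin{lem}\label{lem:limit}
There are integers $m(\eta,\ga)$, depending only on $\eta\in\h$ and $\ga\in Q_+$, such that
\begin{equation}\label{limit}
N(\eta_0,\la_2,\dots,\la_m;\be)=\sum_{0\leqslant\ga\leqslant\be}
m(\eta,\ga)\,N(\eta-\ga,\la_2,\dots,\la_m;\be-\ga).
\end{equation}
Moreover, $m(\eta,0)=1$, and $m(\eta,\ga)=0$ unless $\ka(\eta,\ga)=0$.
\end{lem}

\begin{proof}
We may assume that $z_1=0$. Let $\Lc\subset\CC\times\Yc_\be$ be the closure of the family
$\La^\circ_\be$ with $\la_1=(1-\ep)\eta+\ep\eta_0$, $\ep\in\CC$. Its fibers $\Lc_\ep$ have
pure dimension $n$. For $\ga=\sum\ga_i\al_i$, let $\Lc^\ga$ be the analogous family with the
single site $0$ and with $\be$ replaced by $\ga$. Let $\Gamma^\ga\subset\Yc_\ga$ be the affine
subspace $\{y_i=x^{\ga_i}\}$, of dimension $\sum\ga_i$. Define $m(\eta,\ga)$ as its
multiplicity in the cycle $[\Lc_0^\ga]$. Clearly $m(\eta,0)=1$. If $m(\eta,\ga)\ne0$, then
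\eqref{euler}, restricted to $\Gamma^\ga$, gives $\ka(\eta,\ga)=0$.

Take a component of $\Lc_0$. At its general point write $y_i=x^{\ga_i}\bar y_i$ with
$\bar y_i(0)\ne0$. Near that point, factorization identifies $\Lc$ with
$\Lc^\ga\times\La''$, where $\La''$ is the variety $\La_{\be-\ga}$ for the sites
$z_2,\dots,z_m$. The component is contained in $\Gamma^\ga\times\La''$, so by dimension it
coincides with this product locally. On $\Gamma^\ga$ and at $\ep=0$, the function $\varphi'_i$
in \eqref{fact} equals $-(\al_i,\eta-\ga)/x$. Hence the component is
\[
K^\ga=\big\{(x^{\ga_i}\bar y_i,\,p_i)\ \mid\ (\bar y,\ p\bmod\bar y)\in
\La_{\be-\ga}\text{ for the weights }\eta-\ga,\la_2,\dots,\la_m\big\}.
\]
The same local description at a general point of any $K^\ga$ shows that
$[\Lc_0]=\sum_\ga m(\eta,\ga)[K^\ga]$.

The quotients of the $p_i$ on division by $\bar y_i$ are free coordinates on $K^\ga$, and the
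equations $p_i=(\mu,\al_i)$ determine them. So the intersection number of $K^\ga$ with our
subspace is $N(\eta-\ga,\la_2,\dots,\la_m;\be-\ga)$. The same analysis at $\ep=1$ gives
$[\Lc_1]=[\La_\be]$, since $\eta_0$ is nonresonant. Lemma~\ref{lem:bound} and conservation of
number now give \eqref{limit}.
\end{proof}

\begin{thm}\label{thm:count}
For dominant integral weights, $N(\la_1,\dots,\la_m;\be)=\dim V_\be$.
\end{thm}

\begin{proof}
Define series $E(\eta)$ recursively by $\sum_\ga m(\eta,\ga)E(\eta-\ga)=e^\eta$. Then
\begin{equation}\label{E}
E(\eta)=\sum_{\ga\in Q_+}c_\ga(\eta)\,e^{\eta-\ga},\qquad c_0(\eta)=1,\qquad
c_\ga(\eta)=0\ \text{ unless }\ \ka(\eta,\ga)=0.
\end{equation}
Inverting \eqref{limit} gives
$\chi(\eta,\la_2,\dots)=E(\eta)\,e^{-\eta_0}\chi(\eta_0,\la_2,\dots)$. A site of weight $0$
can be omitted, and $\chi=1$ for $m=0$ by Lemma~\ref{lem:bound}. Induction on $m$ yields
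\[
\chi(\la_1,\dots,\la_m)=\prod_s\frac{E(\la_s)}{E(0)}.
\]
It remains to show that $\chi(\la)=E(\la)/E(0)$ is the character of $L(\la)$ for dominant
integral $\la$. By Proposition~\ref{prop:refl}, this series is $W$-invariant.

Fix $i$, and take $\la$ with $\langle\la,\al_i^\vee\rangle=0$ and
$\langle\la,\al_j^\vee\rangle=k$ for $j\ne i$. A fixed $\ga\notin\mathbb Z\al_i$ has
$\ka(\la,\ga)\ne0$ for large $k$, whereas $\ka(\la,l\al_i)=d_i\,l(l-1)$. The Bethe equation
with one root gives $N(\la;\al_i)=0$ and $N(\eta_0;\al_i)=1$, whence $c_{\al_i}(\la)=-1$.
So, as $k\to\infty$, the $s_i$-invariant series $e^{-\la}\chi(\la)$ converge coefficientwise
to $G=(1-e^{-\al_i})/E(0)$. Thus $G$ is $s_i$-invariant. It has constant term $1$ and is
supported on $-(Q_+\cap s_iQ_+)$, so $G^{-1}$ has the same properties. Therefore
$e^\rho E(0)=e^\rho(1-e^{-\al_i})G^{-1}$ changes sign under $s_i$.

It follows that $e^\rho E(\la)=\chi(\la)\,e^\rho E(0)$ is $W$-anti-invariant for every
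dominant integral $\la$. We finish as in \cite[Sec.~10.4]{k}. In each $W$-orbit in its
support choose an element $\la+\rho-\ga$ with $\ga$ of minimal height. This element is
dominant, and \eqref{E} gives $(\ga,\,(\la+\rho)+(\la+\rho-\ga))=0$. Hence $\ga=0$, and
\[
e^\rho E(\la)=\sum_{w\in W}\operatorname{sgn}(w)\,e^{w(\la+\rho)}.
\]
The Weyl--Kac character formula completes the proof.
\end{proof}

\section{Bethe vectors and commuting operators}\label{sec:vec}

For $C\subset[n]$ define, summing over all orderings $(a_1,\dots,a_k)$ of $C$,
\[
\om_C(z)=\sum\frac{f_{i(a_1)}\cdots f_{i(a_k)}}
{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})(t_{a_k}-z)},\qquad\om_\varnothing(z)=1 .
\]
For $C\ne\varnothing$, let $\theta_C$ be the same sum without the factor $t_{a_k}-z$. It takes
values in $\n_-$. Indeed, for $|C|\geqslant2$ it vanishes at $t_a=\infty$, and its residue at
the simple pole $t_a=t_b$ is $\theta_{C\sm a}$ with $f_{i(b)}$ replaced by
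$[f_{i(a)},f_{i(b)}]$; now use induction. Let $v_s$ be the highest vectors, and set
\[
\om_D=\sum_{D=D_1\sqcup\dots\sqcup D_m}\om_{D_1}(z_1)v_1\otimes\dots\otimes\om_{D_m}(z_m)v_m,
\qquad\om=\om_{[n]}.
\]
For $e\in\n_+$ and disjoint $C,D\subset[n]$ put
\[
\psi_e(C)=(e,\theta_C),\qquad
B(C,D)=\sum_{a\in C,\,b\in D}\frac{(\be_a,\be_b)}{t_a-t_b},\qquad
B_s(C,D)=B(C,D)-\sum_{a\in C}\frac{(\be_a,\la_s)}{t_a-z_s}.
\]
The following identities are versions of those in \cite{sv} and \cite{fmtv}. The proof applies
to the Lie algebra attached to any symmetrizable complex matrix, and to any highest weight
modules.

\begin{lem}\label{lem:id}
For $a\in S\subset[n]$ and $e,e'\in\n_+$ we have
\begin{align}
(t_a-z)\,\om_S(z)&=\sum_{a\in C\subset S}\theta_C\,\om_{S\sm C}(z),\label{id1}\\
e\,\om_S(z_s)v_s&=-\sum_{S=C\sqcup D}\psi_e(C)\,B_s(C,D)\,\om_D(z_s)v_s,\label{id2}\\
\psi_{[e,e']}(S)&=\sum_{S=C\sqcup C'}B(C,C')\,\psi_e(C)\,\psi_{e'}(C'),\label{id3}
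\end{align}
where $C$ and $C'$ are nonempty.
\end{lem}

\begin{proof}
For \eqref{id1}, write $t_a-z$ in each term as the sum of the factors of the denominator
from the position of $a$ onwards.

Consider \eqref{id2} for $e=e_i$. This operator removes a factor with a label $a$ of color
$i$. Fix the remaining ordering $(b_1,\dots,b_k)$, and put $u_0=0$, $u_j=1/(t_a-t_{b_j})$ and
$u_{k+1}=1/(t_a-z_s)$. Inserting $a$ after the first $j$ labels multiplies the coefficient by
$u_{j+1}-u_j$. The total factor is therefore
\[
\sum_{j=0}^k\Big(\al_i,\ \la_s-\sum_{l>j}\be_{b_l}\Big)(u_{j+1}-u_j)=-B_s(a,S\sm a),
\]
as required.

Suppose that \eqref{id2} holds for $e'$. Apply it in a Verma module and compare the
coefficients of $z_s^{-1}$ at infinity. This shows that the $\n_-$-component of
$[e',\theta_S]$ is $\sum B(C,C')\,\psi_{e'}(C')\,\theta_C$. Pairing with $e$ gives \eqref{id3}
for this $e'$ and all $e$. Finally, if \eqref{id2} holds for $e$ and $e'$, then it holds for
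$[e,e']$, by \eqref{id3} and the identity
\[
B_s(C',C\cup D)B_s(C,D)-B_s(C,C'\cup D)B_s(C',D)=-B(C,C')\,B_s(C\cup C',D).\qedhere
\]
\end{proof}

To treat the variables $t_a$ separately, we pass to the {\em labelled} Lie algebra $\wt\g$
attached to the symmetric matrix $[(\be_a,\be_b)]_{a,b\in[n]}$ as in \cite[Ch.~1]{k}. It has
one simple root $\wt\al_a$ for each label, and a nondegenerate invariant form
\cite[Theorem~2.2]{k}. Choose weights with $(\wt\la_s,\wt\al_a)=(\la_s,\be_a)$ and
$(\wt\mu,\wt\al_a)=(\mu,\be_a)$, and let $\wt V$ be the tensor product of the irreducible
modules $L(\wt\la_s)$. Tildes will mark objects built from $\wt\g$. For $D\subset[n]$, let
$\wt V_D$ be the weight space spanned by the monomials which contain each $\wt f_a$, $a\in D$,
once and no other generators. The group $\Sym_D$ of color-preserving permutations of $D$ acts
on it. We write $\Sym=\Sym_{[n]}$.

\begin{lem}\label{lem:forget}
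The substitution $\wt f_a\mapsto f_{i(a)}$ defines an $\Sym_D$-invariant map
$c:\wt V_D\to V_{\be_D}$. It restricts to an isomorphism from $(\wt V_D)^{\Sym_D}$, which
multiplies the Shapovalov form by $|\Sym_D|$.
\end{lem}

\begin{proof}
For labelled monomials $w,w'$ with unlabelled images $\bar w,\bar w'$ we have
$\langle\bar w,\bar w'\rangle=\sum_{\sigma\in\Sym_D}\langle\sigma w,w'\rangle$. This follows by
induction on $|D|$, since $e_i^{(s)}\bar w'$ is the image of $\sum_{i(b)=i}\wt e_b^{\,(s)}w'$.
Both weight spaces are the quotients of the spans of monomials by the radicals of these
forms, and the claims follow.
\end{proof}

We thus identify $V_{\be_D}^*$ with the $\Sym_D$-invariants in $\wt V_D^*$. For
$\phi\in\wt V_D^*$ write $\om_\phi=\phi(\wt\om_D)$. Let $\wt\Fc\subset\CC(t_1,\dots,t_n)$ be
the $\CC[t]$-module generated by all products
\begin{equation}\label{prod}
\psi_{e^1}(C_1)\cdots\psi_{e^k}(C_k)\,\om_\phi,\qquad[n]=C_1\sqcup\dots\sqcup C_k\sqcup D,
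\end{equation}
where $\phi\in\wt V_D^*$ and $e^j\in\wt\g$ has weight $\sum_{a\in C_j}\wt\al_a$. It is finitely
generated and contains $1$. Introduce the submodule
\[
\Jc=\sum_a\big(\di_a\Phi-(\mu,\be_a)\big)\,\wt\Fc.
\]
It is contained in $\CC(t)$, and congruences modulo $\Jc$ are taken there. For admissible
$\mu$, define operators on $\wt V_{[n]}$ by
\begin{equation}\label{X}
X_a=Z_a-\sum_{C\ni a}\frac{\wt f_C\,\wt e_C}{(\mu,\be_C)}.
\end{equation}
Here $Z_a$ acts by $z_s$ on monomials with $\wt f_a$ in the $s$-th factor, and
$\wt f_C\wt e_C$ is the sum over dual bases for the root $\sum_{a\in C}\wt\al_a$. These
operators are symmetric for the Shapovalov form, and $\Sym$ permutes them.

\begin{lem}\label{lem:red}
Let $\mu$ be admissible. Then $t_a\,\om_\phi\equiv\om_{\phi\circ X_a}$ modulo $\Jc$ for
$\phi\in\wt V_{[n]}^*$, and every element of $\wt\Fc$ is congruent to some $\om_\phi$ with
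$\phi\in\wt V^*_{[n]}$.
\end{lem}

\begin{proof}
Write $\di_C\Phi=\sum_{a\in C}\di_a\Phi$. By \eqref{id1} and \eqref{id2},
\[
t_a\,\wt\om=Z_a\wt\om+\sum_{C\ni a}\wt\theta_C\,\wt\om_{[n]\sm C},\qquad
\wt f_C\wt e_C\,\wt\om=-\di_C\Phi\cdot\wt\theta_C\,\wt\om_{[n]\sm C}.
\]
The coordinates of $\wt\theta_C\wt\om_{[n]\sm C}$ lie in $\wt\Fc$, so we may replace
$\di_C\Phi$ by $(\mu,\be_C)$. This gives the first claim.

Multiply a product \eqref{prod} with $k\geqslant1$ by $\di_{C_1}\Phi$. By \eqref{id3}, each
term $B(C_1,C_j)$ merges two factors into $\psi_{[e^1,e^j]}(C_1\cup C_j)$. By \eqref{id2}, the
remaining terms turn $\psi_{e^1}(C_1)\,\om_\phi$ into $-\om_{\phi\circ e^1}$. The result is a
sum of products with $k-1$ factors $\psi$. It is also congruent to $(\mu,\be_{C_1})$ times the
original product. By induction each product \eqref{prod} is congruent to one with $k=0$. The
first claim takes care of the polynomial coefficients.
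\end{proof}

The $\Sym$-invariant rational functions of $t$ form the function field of $\La_\be$. Set
\[
\Fc=\wt\Fc^{\,\Sym},\qquad\Gc=\CC[\La_\be]\cdot\Fc .
\]
Then $\Gc$ is a nonzero fractional ideal on $\La_\be$. Let $\Ic$ be the ideal of
$\Xc_\be(\mu)$. It is generated by the coefficients $q_{ik}$ of the polynomials
$p_i-(\mu,\al_i)\bmod y_i$. Since $\di_a\Phi-(\mu,\be_a)=\sum_kq_{i(a)k}\,t_a^k$, we have
\begin{equation}\label{avg}
\operatorname{av}\Jc\subset\Ic\Gc,\qquad\text{and also}\qquad\Gc=\Fc+\Ic\Gc,
\end{equation}
where $\operatorname{av}$ is averaging over $\Sym$. The second relation holds because
$\CC[\La_\be]=\CC[y]+\Ic$, where $\CC[y]$ is the algebra generated by the coefficients of the
$y_i$.

\begin{lem}\label{lem:free}
Let $\mu$ be arbitrary. If $\Gc/\Ic\Gc$ is finite-dimensional, then $\Xc_\be(\mu)$ is a finite
complete intersection of length at most $\dim\Gc/\Ic\Gc$. If equality holds, then $\Gc$ is
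free of rank one at each point of $\Xc_\be(\mu)$.
\end{lem}

\begin{proof}
By Nakayama's lemma the support of $\Gc/\Ic\Gc$ is $\Xc_\be(\mu)$. At each of its points
$\xi$, the local ring $\Oc_\xi$ of $\La_\be$ is regular by Proposition~\ref{prop:smooth}, and
the $n$ generators of $\Ic$ form a system of parameters. Since $\Gc$ has rank one, the
Samuel multiplicities satisfy
\[
\dim\Gc_\xi/\Ic\Gc_\xi\geqslant e(\Ic,\Gc_\xi)=e(\Ic,\Oc_\xi)=\dim\Oc_\xi/\Ic\Oc_\xi,
\]
with equality only if $\Gc_\xi$ is Cohen--Macaulay \cite[Sec.~4.7]{bh}. In that case $\Gc_\xi$
is free by the Auslander--Buchsbaum formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:red} and \eqref{avg}, the map
\begin{equation}\label{map}
V_\be^*\to\Gc/\Ic\Gc,\qquad\phi\mapsto\phi(\om),
\end{equation}
is surjective. The length of $\Xc_\be(\mu)$ is $\dim V_\be$ by Theorem~\ref{thm:count}. Hence
Lemma~\ref{lem:free} shows that \eqref{map} is bijective, and that $V_\be^*$ is a free
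$\CC[\Xc_\be(\mu)]$-module of rank one. So is its dual $V_\be$, since a complete intersection
is Gorenstein. Let $\Bc\subset\End V_\be$ be the image of $\CC[\Xc_\be(\mu)]$. It is its own
centralizer.

If $g$ generates $\Gc_\xi$, then $\om/g$ is regular at $\xi$. Its value is the functional on
$V_\be^*$ given by the surjection onto the fiber of $\Gc$ at $\xi$. So it is nonzero and spans
the eigenline of the character $\xi$.

The algebra $\Bc$ is generated by the images $P_{ik}$ of the power sums
$\sum_{i(a)=i}t_a^k$. By Lemma~\ref{lem:red},
\begin{equation}\label{P}
P_{ik}\circ c=c\circ\sum_{i(a)=i}X_a^k .
\end{equation}
Thus $P_{ik}$ is symmetric by Lemma~\ref{lem:forget}. For real parameters it is a real
operator, and the Shapovalov form is positive definite on the real form of $V$
\cite[Theorem~11.7]{k}. Then $\Bc$ is semisimple and its generators have real eigenvalues.
This proves the assertions about real parameters.

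It remains to show that $T_h,H_s\in\Bc$. By \eqref{id2}, for any $s,s'$ and $\ga>0$,
\[
f^{(s)}_\ga e^{(s')}_\ga\,\om=-\sum B_{s'}(C,D_{s'})\,\theta_C^{(s)}\,
\big(\om_{D_1}(z_1)v_1\otimes\dots\otimes\om_{D_m}(z_m)v_m\big),
\]
summed over the decompositions $[n]=C\sqcup D_1\sqcup\dots\sqcup D_m$ with $\be_C=\ga$. The
same formula holds over $\wt\g$ for the operator
$\sum_{\be_C=\ga}\wt f_C^{(s)}\wt e_C^{\,(s')}$. The values of $\wt\om$ span $\wt V_{[n]}$,
since iterated residues at the sites pick out the individual monomials. Therefore $c$
intertwines these two operators. Up to additive constants, it then intertwines
$\sum_a(\be_a,h)X_a$ with $-T_h$, and $\wt H_s$ with $H_s$. The first statement and \eqref{P}
give $T_h\in\Bc$.

The operators $\wt H_s$ and $\wt T_h$ commute \cite{fmtv}. Indeed, $\wt\Omega$ is invariant,
so their commutator equals
\[
\Big[h^{(s)},\sum_{\al>0}\wt f_\al\wt e_\al\Big]+\sum_{s'\ne s}\big[\wt\Omega_{ss'},h^{(s)}\big]=0 .
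\]
Up to a constant, each $X_a$ is $-\wt T_h$ for a suitable $h$. Hence $H_s$ commutes with all
$P_{ik}$, and so belongs to $\Bc$.
\end{proof}

Formula \eqref{P} describes the action of the quantum Mishchenko--Fomenko algebra through
powers of the quadratic operators \eqref{X}.

\begin{prop}\label{prop:fin}
Let $\g$ be finite-dimensional and simple, let $m=1$, and let $\mu$ be regular and admissible.
Then $\Bc$ is the image of $\Ac_\mu$ in $\End V_\be$.
\end{prop}

\begin{proof}
We may take $z_1=0$. For nonresonant $\la$, the Verma modules over $\g$ and $\wt\g$ have no
radical in the weights concerned, by the Casimir argument. So Lemma~\ref{lem:forget} applies
to them, and the resulting map $c$ between weight spaces of enveloping algebras does not
depend on $\la$. Hence \eqref{P} defines operators $P_{ik}$ on the Verma weight space
$M(\la)_\be$ for all $\la$, polynomial in $\la$ and compatible with $M(\la)\to L(\la)$. By
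Theorem~\ref{thm:A} they commute with $T_h$ for all sufficiently dominant $\la$, and so for
all $\la$.

For $\la=k\la_0$ and $k\to\infty$, the operator $k^{-1}T_h$ has a limit which is triangular in
a Poincar\'e--Birkhoff--Witt basis $\prod f_\al^{\,l_\al}$. Its eigenvalues are
$\sum l_\al(\al,h)(\al,\la_0)/(\al,\mu)$. They are distinct for generic $\la_0,\mu,h$. The
algebra $\Ac_\mu$ is commutative, contains the elements \eqref{quad}, and has generators
polynomial in $\mu$ \cite{r1}, \cite{fft}. So it commutes with the $P_{ik}$ for generic
$(\la,\mu)$, and by continuity for the given values. Its image is therefore contained in
$\Bc$. Equality follows because $\Ac_\mu$ has a cyclic vector in $L(\la)$ \cite{ffr}.
\end{proof}

\section{The zero shift}\label{sec:zero}

In this section $\nu=\la-\be$ is dominant, and $\Jc$ and $\Ic$ are defined with $\mu=0$.
We will use the inequality
\begin{equation}\label{dom}
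|\nu'+\rho|^2-|\nu+\rho|^2=(\nu'-\nu,\ \nu'+\nu+2\rho)>0\qquad\text{for dominant }\nu'>\nu .
\end{equation}

\begin{lem}\label{lem:red0}
The map \eqref{map} induces a surjection $(V_\be^\sing)^*\to\Gc/\Ic\Gc$.
\end{lem}

\begin{proof}
By \eqref{id1}, multiplication of $\om_\phi$ by one of its variables gives a sum of terms of
the forms $\om_{\phi'}$ and $\psi_e(C)\,\om_{\phi'}$. Therefore $\wt\Fc$ is spanned by the
products $F=\Psi\,\om_\phi$, where $[n]=S\sqcup D$, $\phi\in\wt V_D^*$, and $\Psi$ is a product
of $k$ factors $\psi_{e^j}(C_j)$, with $S=\bigsqcup C_j$, and of a monomial of some degree $l$
in the variables $t_a$, $a\in S$. Call $k+l$ the {\em order} of $F$. Multiplication by any
$t_a$ raises the order by at most one. A product is {\em lower} than $F$ if it has smaller
order, or the same order and a larger set $S$. By induction and \eqref{avg}, surjectivity of
\eqref{map} will follow if, for $S\ne\varnothing$, we express $\operatorname{av}F$ modulo
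$\operatorname{av}\Jc$ through averages of lower products.

Put $\ga=\be_S$, and suppose first that $\nu+\ga$ is dominant. We may assume that $\phi$ is
supported on one distribution $D=D_1\sqcup\dots\sqcup D_m$ of labels among the tensor factors.
We have
\begin{equation}\label{eul0}
\sum_{a\in S}t_a\di_a\Phi=\ka(\nu+\ga,\ga)+\sum_sz_sB_s(S,D_s)
+\sum_s\sum_{b\in D_s}B(S,b)\,(t_b-z_s).
\end{equation}
Multiply by $F$. The left hand side then belongs to $\Jc$. By \eqref{id2}, each term
$B_s(C_j,D_s)$ absorbs $\psi_{e^j}(C_j)$ into $\om_\phi$, which gives products of smaller
order. By \eqref{id1}, the last sum replaces $\wt\om_{D_s}(z_s)$ by
$\sum_CB(S,C)\,\wt\theta_C\,\wt\om_{D_s\sm C}(z_s)$. By \eqref{id3} this gives products of the
same order with a larger set $S$. Finally, $\ka(\nu+\ga,\ga)\ne0$ by \eqref{dom}.

Suppose now that $\nu+\ga$ is not dominant. Averaging $\phi$ over $\Sym_D$ does not change
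$\operatorname{av}F$, so we may take $\phi\in V_{\be_D}^*$. This space corresponds to the
weight $\nu+\ga$, in which the integrable module $V$ has no singular vectors. Hence
$\phi=\sum_i\phi_i\circ e_i$. By \eqref{id2},
\begin{equation}\label{ei}
\Psi\,\om_{\phi_i\circ e_i}=\sum_{a\in D,\ i(a)=i}\big(B(a,S)-\di_a\Phi\big)\,
\Psi\,\phi_i(\om_{D\sm a}).
\end{equation}
The terms with $\di_a\Phi$ belong to $\Jc$, since $\psi_{\wt e_a}(a)=1$. By \eqref{id3}, the
others are sums of products of the same order with the set $S\cup a$. This proves
surjectivity. Formula \eqref{ei} with $S=\varnothing$ shows that \eqref{map} kills all
functionals $\phi_i\circ e_i$, and these span the annihilator of $V^\sing_\be$.
\end{proof}

In particular, $\Xc_\be(0)$ is finite by Lemma~\ref{lem:free}. For the opposite bound we need
a descent argument from \cite{mv1}, now applied to colliding roots.

\begin{lem}\label{lem:desc}
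If $\be'\in Q_+$ and $\Xc_{\be'}(0)\ne\varnothing$, then there is a dominant weight
$\nu'\geqslant\la-\be'$ such that $|\nu'+\rho|^2=|\la-\be'+\rho|^2$.
\end{lem}

\begin{proof}
Suppose that $k=\langle\la-\be'+\rho,\al_i^\vee\rangle\leqslant0$ for some $i$. Take a point
of $\Xc_{\be'}(0)$ and its datum $Y_j=y_j$, $U_j=1$. The rational function $\tau_i$ has no
residues and behaves as $x^{k-1}$ at infinity, so $k<0$. Its primitive vanishing at infinity
gives a polynomial solution of \eqref{wr} of degree $\deg y_i+k$. The reproduced datum is a
point of $\Xc_{\be'+k\al_i}(0)$, and $\la-\be'+\rho$ has been reflected by $s_i$. The height
of $\be'$ decreases, so the process ends at a dominant weight.
\end{proof}

\begin{lem}\label{lem:low}
The length of $\Xc_\be(0)$ is at least $\dim V_\be^\sing$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:A} with $\mu=\ep\rho$, $\ep\ne0$. The function
$\Theta=\ep\sum_a(\rho,\be_a)\,t_a$ acts on $V_\be$ as
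$\ep\sum_sz_s(\la_s,\rho)-T_{\ep\rho}$. As $\ep\to0$, this operator tends to
$-\sum_{\al>0}f_\al e_\al$. By complete reducibility, the Casimir operator and \eqref{dom}, the
limit is diagonalizable with kernel $V_\be^\sing$. So exactly $\dim V^\sing_\be$ points of
$\Xc_\be(\ep\rho)$, counted with multiplicities, satisfy $\Theta\to0$. We claim that they stay
bounded.

Take a sequence of such points. After passing to a subsequence, the roots labelled by some set
$S$ tend to infinity and the others converge. Put $\ga=\be_S$. In the factorization
\eqref{fact}, the functions $\varphi''_i$ contributed by the escaping roots tend to zero on
compact sets. Hence the remaining roots converge to a point of $\Xc_{\be-\ga}(0)$. The second
sum rule \eqref{sum} with $C=S$ gives
\[
\ka(\nu+\ga,\ga)=\lim\,\ep\sum_{a\in S}(\rho,\be_a)\,t_a=\lim\Theta=0 .
\]
By Lemma~\ref{lem:desc} there is a dominant $\nu'\geqslant\nu+\ga$ with
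$|\nu'+\rho|^2=|\nu+\rho|^2$. Now \eqref{dom} forces $\ga=0$, which proves the claim.

Thus these points approach $\Xc_\be(0)$. The map $p:\La_\be\to\CC^n$ is finite and flat near
this finite fiber, so the length of the fiber is at least the number of such points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemmas~\ref{lem:free}, \ref{lem:red0} and \ref{lem:low}, the map
$(V_\be^\sing)^*\to\Gc/\Ic\Gc$ is bijective and $\Gc$ is free of rank one near $\Xc_\be(0)$.
As in the proof of Theorem~\ref{thm:A}, it follows that $V_\be^\sing$ is a free module of rank
one over $\CC[\Xc_\be(0)]$ and that $[\om]$ gives its eigenlines.

For small $\ep$, restrict $\Gc$ to the part of $\Xc_\be(\ep\rho)$ near $\Xc_\be(0)$. The
spaces of sections form a holomorphic vector bundle over the $\ep$-disc, with an action of
$\CC[y]$, and $V_\be^*$ maps onto each fiber. Dualizing, we get a holomorphic family of
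$\CC[y]$-modules $U_\ep\subset V_\be$ with $U_0=V_\be^\sing$. For $\ep\ne0$, the space $U_\ep$
is a submodule of the module in Theorem~\ref{thm:A}. So $\CC[y]$ acts on it by symmetric
operators, and the $H_s$ preserve it and commute with this action. These properties pass to
$\ep=0$. As the action on $U_0$ is its own centralizer, it includes the $H_s$.

For real $z_s$ all our constructions are defined over $\mathbb R$, and the Shapovalov form is
positive definite on the real form of $V_\be^\sing$. The coefficients of the $y_i$ therefore
act by diagonalizable operators with real eigenvalues. Hence $\Xc_\be(0)$ is reduced, its
points are real, and the eigenlines are orthogonal.
\end{proof}

\end{document}
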